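\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\opH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Zip}{G\text{-}\mathrm{Zip}^\mu}
\newcommand{\Cz}{C_{\mathrm{zip}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fii}{\mathfrak i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

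\begin{document}
\title{Bounding Weights for Automorphic Forms in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\Fq$ with a minuscule cocharacter $\mu$. The cone conjecture of Goldring and Koskivirta predicts that, up to multiples, the weights of mod $p$ automorphic forms on a Shimura variety, or on any scheme with similar formal properties, are the weights of forms on the stack of $G$-zips. We prove the conjecture when $q\geq 3$ and the parabolic subgroup attached to $\mu$ is defined over $\Fq$. We prove it for Siegel modular varieties of every genus in every characteristic. We also compute the cone of the stack for all $(G,\mu)$, in terms of tensor products in characteristic zero. For example, a multiple of $\kappa$ is the weight of a nonzero Siegel modular form mod $p$ exactly when $\kappa$ is the spectrum of a matrix $pZ^*Z-ZZ^*$.

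Without the rationality hypothesis we obtain an upper bound for the weights, and we show that the conjecture is false in its general form. The method comes from the cohomology of finite groups of Lie type. It rests on a filtration of $k[G]$ under conjugation twisted by Frobenius.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $S$ be the geometric special fiber of a Shimura variety of Hodge type at a prime $p$ of good reduction. It carries vector bundles $\cV(\lambda)$, indexed by the dominant weights of a Levi subgroup $L$ of a reductive group $G$ over $\mathbb F_p$.\footnote{The notation is collected in Section \ref{s:prelim}.} Their sections are the automorphic forms mod $p$. Such forms can have weights that never occur in characteristic zero; the partial Hasse invariants are the first examples. A basic problem is to determine
$$C_S=\{\lambda:\opH^0(S,\cV(\lambda))\neq0\}.$$
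This set depends on the level, so one asks for its saturation $\la C_S\ra$. This is the set of weights having a positive multiple in $C_S$.

The bundles $\cV(\lambda)$ are pulled back along a smooth map $\zeta:S\to\Zip$ to the stack of $G$-zips \cite{PWZ15,Zha18}. Let $\Cz$ be the set of $\lambda$ for which $\cV(\lambda)$ has a nonzero section on this stack. Goldring and Koskivirta isolated the properties of $\zeta$ that should matter. We call a scheme with these properties a \emph{zip scheme}; see Section \ref{ss:zip}. Every connected proper scheme with a smooth surjective map to $\Zip$ is one. Pullback gives $\Cz\subseteq C_S$.

\begin{conj}(\cite[Conj.~2.1.6]{GK18})\label{conj}
Suppose that $(G,\mu)$ is of Hodge type, up to its center. Then $\la C_S\ra=\la\Cz\ra$ for every zip scheme $S$.
\end{conj}

The Hilbert modular case is due to Diamond and Kassaei \cite{DK17} and, independently, to Goldring and Koskivirta \cite{GK18}. The latter paper also treats type $C_2$ and split type $A_2$. The cases of $GSp_6$ with $p\geq5$, and of most unitary groups in at most four variables, are in \cite{GK22}. These proofs descend through a stratification with the help of Hasse invariants, and then compare the result with a separate calculation of $\la\Cz\ra$.

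That calculation is a problem in its own right. Descriptions of the sections on the stack, and several subcones of $\la\Cz\ra$, are given in \cite{Kos19,IK21}. As far as we know, both the conjecture and the cone $\la\Cz\ra$ were unknown for Siegel modular varieties of genus at least four.

Our starting point is a tool of Bendel, Nakano, Parshall, Pillen, Scott and Stewart \cite[\S3]{BNPPSS}, which goes back to \cite{BNP12}. Using the Lang map, they identify the module induced from a finite group of Lie type with $k[G]$ under twisted conjugation. They then filter it by the modules $\opH^0(\eta)\otimes\opH^0(\eta^\star)$, with the second factor twisted by Frobenius. When $\mu$ is central, $\Zip$ is the classifying stack of $G(\Fq)$. We show that their filtration controls the weights of automorphic forms for every $\mu$.

\subsection{The cone conjecture}
The pair $(G,\mu)$ determines a parabolic subgroup $P$ with Levi factor $L$, and an automorphism $\vartheta$ of the root system. We use the hypothesis
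\begin{equation}\tag{$*$}\label{star}
\text{$\mu$ is minuscule, and either $q\geq3$ or $\vartheta^2=1$.}
\end{equation}
For the Siegel datum $\vartheta^2=1$, so \eqref{star} holds for all $q$.

\begin{theorem}\label{thm:main}
Assume \eqref{star}, and assume that $P$ is defined over $\Fq$. Then $\la C_S\ra=\la\Cz\ra$ for every zip scheme $S$.
\end{theorem}

\begin{cor}\label{cor:shimura}
Consider a Shimura variety of Hodge type with hyperspecial level at $p\geq3$, and a place above $p$ at which the reflex field has completion $\mathbb Q_p$. Let $S$ be a smooth toroidal compactification of its geometric special fiber at that place. Then $\la C_S\ra=\la\Cz\ra$.
\end{cor}

The condition on the place is automatic when the reflex field is $\mathbb Q$.

The proof has three steps. In \S\ref{s:bound} we take the leading Taylor coefficient of a form along the smallest stratum of the flag space of $S$. It is a polynomial on a unipotent group. The strata of length one bound its degree along each simple root subgroup, and these bounds make it a highest weight vector in a section of the filtration. In \S\ref{s:filt} we lift a power of such a vector to a function on $G$. In \S\ref{s:rational} we use the Lang map to replace that function by a form on the stack. The rationality of $P$ is needed only in this last step.

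\subsection{The cone of the stack}
Write $V_L(\lambda)$ for the irreducible module of highest weight $\lambda$ for the complex group with the root datum of $L$. Define $V_G(\nu)$ in the same way. Let $\varphi$ be the Frobenius morphism, so that $\varphi^*\nu=q\nu$ when $G$ is split.

\begin{theorem}\label{thm:zip}
Let $q$ and $\mu$ be arbitrary. An $L$-dominant weight $\lambda$ lies in $\la\Cz\ra$ if and only if
$$V_L(\nu)\subseteq V_L(N\lambda)\otimes V_L(\varphi^*\nu)$$
for some $N\geq1$ and some $G$-dominant weight $\nu$.
\end{theorem}

Thus $\la\Cz\ra$ is a projection of a slice of the saturated tensor cone of $L$. The latter is rational polyhedral, with known inequalities \cite{BS00}. For Siegel modular forms the answer is particularly simple. We use the classical normalization, in which the Hodge bundle has weight $(1,0,\dots,0)$.

\begin{cor}\label{cor:siegel}
Let $n\geq2$, let $p$ be any prime, and fix a full level at least $3$ and prime to $p$. For integers $\kappa_1\geq\dots\geq\kappa_n$, the following are equivalent.
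\begin{itemize}
\item[(a)] For some $N\geq1$ there is a nonzero Siegel modular form mod $p$ of genus $n$ and weight $(N\kappa_1,\dots,N\kappa_n)$.
\item[(b)] The $\kappa_i$ are the eigenvalues of $pZ^*Z-ZZ^*$ for some complex $n\times n$ matrix $Z$.
\end{itemize}
\end{cor}

\subsection{Parabolic subgroups that are not rational}
The first two steps of the proof give a bound for any $P$. It differs from Theorem \ref{thm:zip} only in allowing every $L$-constituent of $V_G(\nu)$, in place of the top one.

\begin{theorem}\label{thm:bound}
Assume \eqref{star}. Let $S$ be a zip scheme and $\lambda\in C_S$. Then for some $N\geq1$ and some $G$-dominant $\nu$, the modules $V_G(\nu)|_L$ and $V_L(N\lambda)\otimes V_L(\varphi^*\nu)$ have a common constituent.
\end{theorem}

The difference between the two conditions is real.

\begin{theorem}\label{thm:false}
Let $G=\operatorname{Res}_{\mathbb F_{q^2}/\Fq}GL_3$, and let $\mu$ have signatures $(1,2)$ and $(2,1)$. There is a zip scheme $S$ with $\la C_S\ra\neq\la\Cz\ra$.
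\end{theorem}

For $q=p$ this datum comes, up to the center, from a unitary Shimura variety over a real quadratic field. So Conjecture \ref{conj} is false as stated, and Theorem \ref{thm:main} needs some hypothesis on $P$.

Two questions are left open. The scheme in Theorem \ref{thm:false} is not a Shimura variety, and for Shimura varieties with $P$ not rational we prove only Theorem \ref{thm:bound}. Also, the case $q=2$, $\vartheta^2\neq1$ is not covered by \eqref{star}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Conventions for algebraic groups follow \cite{Jan03}.
\begin{enumerate}
\item $k$: an algebraic closure of $\Fq$, of characteristic $p$.
\item $G$: a connected reductive group over $\Fq$, viewed over $k$, with Frobenius morphism $\varphi$.
\item $T\subseteq B$: a maximal torus and a Borel subgroup, both defined over $\Fq$. The roots of $B$ are negative. The opposite Borel subgroup is $B^+$. The unipotent radicals are $U$ and $U^+$.
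\item $\Pi$: the simple roots. For a root $\alpha$, $x_\alpha(a)$ parametrizes the root subgroup $U_\alpha$. For $\alpha\in\Pi$, $P_\alpha\supset B$ is the minimal parabolic subgroup.
\item $X(T)\supseteq X^+$: the weights and the dominant weights. We put $\eta^\star=-w_0\eta$, with $w_0$ the longest element of the Weyl group.
\item $\hgt\xi=\la\xi,\rho^\vee\ra$: the height. Here $\rho^\vee$ is half the sum of the positive coroots.
\item $\mu$: a dominant cocharacter of $T$. It is minuscule if $\la\alpha,\mu\ra\in\{0,\pm1\}$ for all roots $\alpha$.
\item $L$: the centralizer of $\mu$, with simple roots $I$ and longest Weyl element $w_L$. We put $B_L=B\cap L$, and define $B_L^+$ and $U_L^+$ similarly.
\item $P=LB$, $Q=\varphi(LB^+)$ and $M=\varphi(L)$. The unipotent radicals of $P$ and $Q$ are $U_P$ and $U_Q$.
\item $z=w_Mw_0$, with representative $\dot z$, and $\gamma(g)=\dot z^{-1}\varphi(g)\dot z$.
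\item $\vartheta$: the automorphism of the root system with $\gamma(U_\alpha)=U_{\vartheta\alpha}$. It maps $I$ into $\Pi$. We have $\gamma\circ\alpha^\vee=q(\vartheta\alpha)^\vee$.
\item $\opH^0(\eta)=\{f\in k[G]:f(gb)=\eta(b)^{-1}f(g)\text{ for }b\in B\}$. The analogous modules for $L$ and $M$ are $\opH^0_L(\eta)$ and $\opH^0_M(\eta)$.
\end{enumerate}
The map $\gamma^*$ on $X(T)\otimes\mathbb Q$ is $q$ times an isometry, for an inner product invariant under the Weyl group. Hence $w-\gamma^*$ is invertible for every element $w$ of that group.

\subsection{Zip schemes}\label{ss:zip}
The zip group is
$$E=\{(ul,\,u'\varphi(l)): u\in U_P,\ u'\in U_Q,\ l\in L\}.$$
It acts on $G$ by $(x,y)\cdot g=xgy^{-1}$, and $\Zip=[E\backslash G]$. Write $\hat l=(l,\varphi(l))$. The bundle $\cV(\lambda)$ is attached to $\opH^0_L(\lambda)$ through the projection $E\to L$.

A map $\zeta:S\to\Zip$ amounts to an $E$-torsor $\tilde S\to S$ with an equivariant map $\tilde\zeta:\tilde S\to G$. Sections of $\cV(\lambda)$ on $S$ are then equivariant maps $\tilde S\to\opH^0_L(\lambda)$. Put
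$$\pi(s)=\tilde\zeta(s)\dot z,\qquad E'=E\cap(B\times G).$$
For $e=(x,y)\in E'$ we have $\pi(e\cdot s)=x\pi(s)y'^{-1}$, where $y'=\dot z^{-1}y\dot z$ lies in $B$. If $x$ has torus part $t$, then $y'$ has torus part $\gamma(t)$. We regard a weight $\lambda$ as the character $e\mapsto\lambda(t)$ of $E'$.

The flag space of $S$ is $E'\backslash\tilde S$. Its closed strata of length one are
$$Y_\alpha=E'\backslash\pi^{-1}(P_\alpha),\qquad\alpha\in\Pi.$$
We call $S$ a \emph{zip scheme} if it is connected and of finite type over $k$, the map $\zeta$ is smooth and surjective, and every regular function on each $Y_\alpha$ is locally constant. These are the hypotheses of \cite{GK18}, imposed on one connected component.

\subsection{Bounding coroots}
For $\alpha\in\Pi$ put $\alpha_i=\vartheta^{-i}\alpha$ and $\delta_\alpha=-\sum_{i\geq1}q^{-i}\alpha_i^\vee$. This is a rational cocharacter, and
\begin{equation}\label{eq:delta}
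\la(1-\gamma^*)\nu,\delta_\alpha\ra=\la\nu,\alpha^\vee\ra\qquad\text{for all }\nu.
\end{equation}

\begin{lemma}\label{lem:coroot}
Assume \eqref{star}, and let $\alpha\in\Pi$. Then $\la\alpha,\delta_\alpha\ra<1$. Moreover, with $\theta=(1-\la\alpha,\delta_\alpha\ra)^{-1}$, the cocharacter $\rho^\vee+\theta\delta_\alpha$ is dominant.
\end{lemma}

\begin{proof}
Since $\mu$ is minuscule, $\vartheta$ permutes the set consisting of $\Pi$ and the lowest roots of the irreducible components \cite[VI, \S2.3]{Bou68}. Distinct members of this set have nonpositive pairing.

Put $g_i=\la\alpha,\alpha_i^\vee\ra$. For a simple root $\beta\neq\alpha$, put $c_i=\la\beta-\alpha,\alpha_i^\vee\ra$. The two assertions amount to
$$-\sum_{i\geq1}q^{-i}g_i<1\qquad\text{and}\qquad\sum_{i\geq1}q^{-i}c_i\leq1.$$

Suppose that $q\geq3$. We have $g_i\geq-2$ for all $i$, and $g_i=2$ for some $i\geq1$. This gives the first inequality. If $\alpha$ lies in a component of type $A_1$, then $c_i\leq2$ for all $i$, which gives the second.

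In all other components $g_i\geq-1$. Hence $c_i\leq3$, and $c_i\leq1$ unless $\alpha_i=\beta$. If $\alpha_1\neq\beta$, the sum is at most $1/q+3/(q^2-q)<1$. If $\alpha_1=\beta$, then $c_i=g_{i-1}-g_i$, and the sum equals
$$\frac2q-\Big(1-\frac1q\Big)\sum_{i\geq1}q^{-i}g_i\ \leq\ \frac3q\ \leq\ 1.$$

Now suppose that $\vartheta^2=1$. The first expression is $(-qg_1-2)/(q^2-1)\leq2/(q+1)$. The second is $(qc_1+c_2)/(q^2-1)$, and $c_2\leq-2$. If $\alpha_1\neq\beta$, then $c_1\leq2$. If $\alpha_1=\beta$, then $c_1=-c_2\leq3$. In both cases the sum is at most $3/(q+1)\leq1$.
\end{proof}

\section{Filtrations under twisted conjugation}\label{s:filt}

\subsection{Preliminaries}
In this section $q$ and $\mu$ are arbitrary. Let $H$ be either $U_P$ or the trivial group. Let $\cR_H(\lambda)$ be the space of morphisms $f:G\to\opH^0_L(\lambda)$ such that
$$f(u\,l\,g\,\varphi(l)^{-1}u')=l\cdot f(g)\qquad(u\in H,\ l\in L,\ u'\in U_Q).$$
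Thus $\cR_{U_P}(\lambda)=\opH^0(\Zip,\cV(\lambda))$. For $\eta\in X^+$, let $\cM_H(\lambda,\eta)$ be the space of $U_L^+$-fixed vectors of weight $\gamma^*\eta$ in $\opH^0_L(\lambda)\otimes\opH^0(\eta)^H$.

We use three standard facts.
\begin{itemize}
\item[(F1)] The $G\times G$-module $k[G]$ has an exhaustive increasing filtration with sections $\opH^0(\eta)\otimes\opH^0(\eta^\star)$, one for each $\eta\in X^+$ \cite{Kop84}, \cite[II.4.20]{Jan03}.
\item[(F2)] We have $\opH^0(\nu)^{U_Q}\cong\opH^0_M(\nu)$ and $\opH^0(\eta)^{U_P}\cong\opH^0_L(w_Lw_0\eta)$. The fixed points of $U_P$ or $U_Q$ on an irreducible $G$-module form an irreducible module for the Levi factor \cite[II.2.11]{Jan03}.
\item[(F3)] Good filtrations are preserved by tensor products and by restriction to Levi subgroups \cite[II.4.21, II.4.24]{Jan03}.
\end{itemize}

\subsection{Passage between $G$ and the sections}
Part (a) below is the argument of \cite[\S3]{BNPPSS} in degree zero. Part (b) is a converse up to multiples.

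\begin{prop}\label{prop:filt}
(a) $\dim\cR_H(\lambda)\leq\sum_{\eta\in X^+}\dim\cM_H(\lambda,\eta)$.

(b) If $\cM_H(\lambda,\eta)\neq0$, then $\cR_H(N\lambda)\neq0$ for some $N\geq1$.
\end{prop}

\begin{proof}
(a) The space $\cR_H(\lambda)$ is a space of invariants in $k[G]\otimes\opH^0_L(\lambda)$. By (F1) and left exactness, its dimension is at most the sum over $\eta$ of the dimensions of
$$\big(\opH^0_L(\lambda)\otimes\opH^0(\eta)^H\otimes\opH^0(\eta^\star)^{U_Q}\big)^L,$$
where $L$ acts on the last factor through $\varphi$.

By (F2), the dual of that factor is the Weyl module for $M$ of highest weight $z\eta$. As an $L$-module it is generated by a $U_L^+$-fixed vector of weight $\varphi^*(z\eta)=\gamma^*\eta$. Evaluation at this vector embeds the displayed space in $\cM_H(\lambda,\eta)$.

(b) Let $G_H=G$ if $H=1$, and let $G_H=L$ if $H=U_P$. Let $D$ be the irreducible $G$-module of highest weight $\eta^\star$, and let $v\in D$ be a lowest weight vector. By (F2) and duality, the coinvariants $D_H$ form an irreducible $G_H$-module. Hence $J=\Hom(D^{U_Q},D_H)$ is an irreducible $G_H\times M$-module. We let $L$ act on $J$ through $l\mapsto\hat l$.

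For $g\in G$, let $\Xi(g)\in J$ be the composite
$$D^{U_Q}\subseteq D\xrightarrow{\ g\ }D\to D_H.$$
The map $\Xi$ is nonzero, invariant under $H\times U_Q$, and equivariant for $G_H\times M$. So the closure of its image in $\mathbb P(J)$ contains the unique closed $G_H\times M$-orbit.

Let $\xi$ be a highest weight vector of $(D^{U_Q})^*$. Consider the complete variety
$$\mathcal Y=L/B_L\times G_H\dot w_0B/B\times L/B_L^+$$
and the $L$-equivariant morphism
$$\iota:\mathcal Y\to\mathbb P(\opH^0_L(\lambda)^*)\times\mathbb P(J),\qquad(l_1,g,l_2)\mapsto\big([\mathrm{ev}_{l_1}],\,[\overline{gv}\otimes\varphi(l_2)\xi]\big).$$
Its second component takes values in the closed orbit. Sections of $\iota^*\cO(1,1)$ are functions of $(l_1,g,l_2)$ that transform under right translation by the characters $-\lambda$, $-\eta$ and $\gamma^*\eta$.

View a nonzero $\Phi\in\cM_H(\lambda,\eta)$ as a function on $L\times G$. Then
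$$\sigma(l_1,g,l_2)=\Phi(l_2^{-1}l_1,\,l_2^{-1}g)$$
is an $L$-invariant section of $\iota^*\cO(1,1)$. It is nonzero, because $HG_H\dot w_0B$ is dense in $G$. Choose $y\in\mathcal Y$ with $\sigma(y)\neq0$.

We claim that $\iota(y)$ is semistable for $L$ and $\cO(1,1)$. If not, the Hilbert--Mumford criterion \cite[Thm.~2.1]{MFK94} gives a cocharacter that drives the fiber of $\cO(-1,-1)$ at $\iota(y)$ to the zero section. Since $\mathcal Y$ is complete, the same happens to the fiber of $\iota^*\cO(-1,-1)$ at $y$. This is impossible, since $\sigma$ is an invariant function on that bundle which vanishes on the zero section but not on this fiber.

So there is an $L$-invariant form $h$ of some bidegree $(N,N)$, with $N\geq 1$, that does not vanish at $\iota(y)$. Define $f(g)(l)=h(\mathrm{ev}_l,\Xi(g))$. Then $f\in\cR_H(N\lambda)$. The point $\iota(y)$ lies in the closure of the set of points $([\mathrm{ev}_l],[\Xi(g)])$, so $f\neq0$.
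\end{proof}

\subsection{Proof of Theorem \ref{thm:zip}}
By (F2) and (F3), the $L$-module $\opH^0_L(\lambda)\otimes\opH^0(\eta)^H$ has a good filtration. Hence $\dim\cM_H(\lambda,\eta)$ is the multiplicity of $\opH^0_L(\gamma^*\eta)$ in that filtration, and it can be read off from characters. Put $\nu=\eta^\star$. Then $\gamma^*\eta=-w_L\varphi^*\nu$ and $w_Lw_0\eta=-w_L\nu$. Therefore
\begin{equation}\label{eq:mult}
\begin{aligned}
\dim\cM_{U_P}(\lambda,\eta)&=\dim\Hom_L\big(V_L(\nu),V_L(\lambda)\otimes V_L(\varphi^*\nu)\big),\\
\dim\cM_{1}(\lambda,\eta)&=\dim\Hom_L\big(V_G(\nu),V_L(\lambda)\otimes V_L(\varphi^*\nu)\big).
\end{aligned}
\end{equation}
The theorem follows from the first formula and Proposition \ref{prop:filt}. \qed

\begin{remark}
The ring $\bigoplus_\lambda\cR_{U_P}(\lambda)$ equals
$$\big(k[G]^{U_P\times U_Q}\otimes k[L]^{U\cap L}\big)^L.$$
Both tensor factors are finitely generated \cite[Thm.~16.4]{Gro97}, and $L$ is reductive. So this ring is finitely generated, as conjectured in \cite{Kos19}.
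\end{remark}

\section{Bounding weights on zip schemes}\label{s:bound}

In this section we assume \eqref{star} and prove Theorem \ref{thm:bound}.

\subsection{A preliminary lemma}
The following criterion is standard and applies to any reductive group.

\begin{lemma}\label{lem:extend}
Let $\eta\in X(T)$ and $\phi\in k[U^+]$. Then $\phi$ is the restriction of an element of $\opH^0(\eta)$ if and only if
$$\deg_a\phi(ux_\alpha(a))\leq\la\eta,\alpha^\vee\ra\qquad(u\in U^+,\ \alpha\in\Pi).$$
\end{lemma}

\begin{proof}
We must decide when the function $ub\mapsto\phi(u)\eta(b)^{-1}$ on $U^+B$ extends to $G$. The open sets $U^+P_\alpha$ cover $G$ outside codimension two, so it suffices to extend to each of them. On each coset $uP_\alpha$ this is the case $G=SL_2$, where $\opH^0(n)$ restricts to the polynomials of degree at most $n$.
\end{proof}

\subsection{Leading terms}
Let $S$ be a zip scheme, and let $f$ be a nonzero section of $\cV(\lambda)$ on $S$. Define $F\in\cO(\tilde S)$ by $F(s)=f(s)(1)$. Then
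\begin{equation}\label{eq:F}
F(e\cdot s)=\lambda(e)F(s)\quad(e\in E'),\qquad F(\hat l\cdot s)=f(s)(l^{-1})\quad(l\in L).
\end{equation}
In particular $F\neq0$. The scheme $\tilde S$ is smooth and connected, and $\tilde B=\pi^{-1}(B)$ is nonempty.

Say that $\phi\in k[U^+]$ has \emph{degree} $\beta$ if $\phi(tut^{-1})=\beta(t)\phi(u)$ for $t\in T$. Degrees lie in $\mathbb N\Pi$. Let $\fii_j$ be the ideal spanned by the functions whose degree has height at least $j$.

Composing $\pi$ with the projection $U^+B\to U^+$ gives a smooth map from a neighborhood of $\tilde B$ to $U^+$. Its fiber over $1$ is $\tilde B$. We write $\fii\cO$ for the extension of an ideal $\fii$ along this map. By flatness, extension commutes with finite intersections, and
$$\fii_j\cO/\fii_{j+1}\cO=\cO_{\tilde B}\otimes(\fii_j/\fii_{j+1}).$$

By Krull's theorem there is a largest $m$ with $F\in\fii_m\cO$. Let $F_0\in\cO(\tilde B)\otimes(\fii_m/\fii_{m+1})$ be the class of $F$. Evaluate $F_0$ at a point of $\tilde B$ where it is nonzero, and take a nonzero homogeneous component. This gives $\phi\in k[U^+]$ of some degree $\beta$ of height $m$. Define the rational weight $\eta$ by
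\begin{equation}\label{eq:eta}
(1-\gamma^*)\eta=\beta-\lambda.
\end{equation}
The next two lemmas bound the degree of $\phi$ under left and right translation.

\begin{lemma}\label{lem:left}
For $\alpha\in I$ and $u\in U^+$ we have $\deg_a\phi(x_\alpha(a)u)\leq\la\lambda,\alpha^\vee\ra$.
\end{lemma}

\begin{proof}
Consider the function $F'(a,s)=F(\widehat{x_\alpha(a)}\cdot s)$ on $\mathbb A^1\times\tilde S$. By \eqref{eq:F} and Lemma \ref{lem:extend} for $L$, it is a polynomial in $a$ of degree at most $\la\lambda,\alpha^\vee\ra$. Filter the functions near $\{0\}\times\tilde B$ by height, giving $a$ height one.

If $\pi(s)=ub$ with $u\in U^+$ and $b\in B$, then
$$\pi(\widehat{x_\alpha(a)}\cdot s)=x_\alpha(a)\,u\,b\,x_{\vartheta\alpha}(ca^q)$$
for a constant $c$. The root $\vartheta\alpha$ is simple. So, for $a$ near $0$, we have $b\,x_{\vartheta\alpha}(ca^q)\in x_{\vartheta\alpha}(a')B$, where $a'$ is a regular function divisible by $a^q$. The new $U^+$-coordinate is therefore $x_\alpha(a)\,u\,x_{\vartheta\alpha}(a')$.

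Since $a'$ has height at least $q>1$, the last factor does not affect leading terms. The action also changes each coefficient function only by a multiple of $a$. Hence $F'$ has order at least $m$, and its class in height $m$ is $F_0$ with $u$ replaced by $x_\alpha(a)u$. This class has degree at most $\la\lambda,\alpha^\vee\ra$ in $a$. The bound passes to values and to homogeneous components.
\end{proof}

Hasse functions on the strata $Y_\alpha$ are also the starting point of \cite{GK18}. Here we apply them to a Taylor coefficient of $F$ normal to $Y_\alpha$, chosen by means of Lemma \ref{lem:coroot}.

\begin{lemma}\label{lem:right}
For $\alpha\in\Pi$ and $u\in U^+$ we have $\deg_a\phi(ux_\alpha(a))\leq\la\eta,\alpha^\vee\ra$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_\alpha$ and $\chi=\rho^\vee+\theta\delta$, as in Lemma \ref{lem:coroot}. Write $U^+=N_\alpha U_\alpha$, where $N_\alpha$ is the unipotent radical of the parabolic subgroup opposite to $P_\alpha$. Use the coordinates $u=nx_\alpha(a)$. Let $i$ be the degree of $\phi$ in $a$. The coefficient of $a^i$ is a function on $N_\alpha$ of degree $\xi'=\beta-i\alpha$. We must show that $i\leq\la\eta,\alpha^\vee\ra$.

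Let $\tilde P=\pi^{-1}(P_\alpha)$. It is smooth, and it contains $\tilde B$ as a smooth divisor with local equation $a$. Remove from $\tilde S$ the components of $\tilde P$ that do not meet $\tilde B$. What remains is stable under the connected group $E'$.

\emph{Step 1: a coefficient along $\tilde P$.}
Order $\mathbb N\Pi$ coefficientwise. For $\xi\in\mathbb N\Pi$, let $\fa_\xi\subset k[N_\alpha]$ be spanned by the functions of degree $\not\leq\xi$. Let $\fb_\xi$ be the sum of $\fa_\xi$ and the functions of degree $\xi$. Both are ideals of finite codimension. Since $N_\alpha$ is a neighborhood of the base point of $G/P_\alpha$, they define ideal sheaves on $G/P_\alpha$.

The group $B$ acts on the infinitesimal neighborhoods of the base point, and $U$ changes a homogeneous function only by terms of larger degree. So both ideal sheaves are $B$-stable, and $B$ acts on $\fb_\xi/\fa_\xi$ by a character. We extend them along the smooth $E'$-equivariant map $\tilde S\to G/P_\alpha$, whose fiber over the base point is $\tilde P$.

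Let $\mathcal S$ be the set of $\xi$ with $F\notin\fa_\xi\cO$. It contains $\xi'$. Indeed, the leading term of an element of $\fa_{\xi'}\cO\cap\fii_m\cO$ involves no function on $N_\alpha$ of degree $\xi'$.

As $\chi$ is dominant and rational, we may choose a minimal element $\xi$ of $\mathcal S$ at which $\la\,\cdot\,,\chi\ra$ takes its least value on $\mathcal S$. We have $\fb_\xi=\bigcap_{\xi''<\xi}\fa_{\xi''}$. So $F$ lies in $\fb_\xi\cO$, and it has a nonzero class in
$$\fb_\xi\cO/\fa_\xi\cO=\cO_{\tilde P}\otimes(\fb_\xi/\fa_\xi).$$
Let $c\in\cO(\tilde P)$ be a nonzero coordinate of this class. By \eqref{eq:F},
$$c(e\cdot s)=(\lambda-\xi)(e)\,c(s)\qquad(e\in E').$$
Moreover $F\in\fii_m\cO\cap\fb_\xi\cO$. Comparing monomials in $n$ and $a$, we see that $c$ vanishes to order at least $m-\hgt\xi$ along $\tilde B$.

\emph{Step 2: bounding the order of $c$.}
Let $r_\alpha$ be the reflection in $\alpha$. For $\nu\in X(T)$, define a rational function $h_\nu$ on $P_\alpha$ by $h_\nu(u\dot r_\alpha b)=\nu(b)$, where $u\in U$ and $b\in B$. A calculation in $SL_2$ shows that its divisor is $-\la\nu,\alpha^\vee\ra B$. The function $h_\nu\circ\pi$ on $\tilde P$ transforms under $E'$ by the character $r_\alpha\nu-\gamma^*\nu$.

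Let $\nu$ be the rational weight with $r_\alpha\nu-\gamma^*\nu=\lambda-\xi$, and put $j=-\la\nu,\alpha^\vee\ra$. Then $(1-\gamma^*)\nu=\lambda-\xi-j\alpha$. Pairing with $\delta$ and using \eqref{eq:delta} gives
$$j=\theta\la\xi-\lambda,\delta\ra.$$

Choose $d\geq1$ with $d\nu\in X(T)$. The function $c^d/(h_{d\nu}\circ\pi)$ is $E'$-invariant. If $m-\hgt\xi>j$, then it is regular on $\tilde P$ and vanishes on $\tilde B$. By the hypothesis on $Y_\alpha$ it is then zero, since every component of $\tilde P$ meets $\tilde B$. This contradicts $c\neq0$. Hence $m\leq\hgt\xi+j$.

\emph{Step 3: comparison.}
By Step 2 and the choice of $\xi$,
\begin{align*}
m\ &\leq\ \la\xi,\chi\ra-\theta\la\lambda,\delta\ra\ \leq\ \la\xi',\chi\ra-\theta\la\lambda,\delta\ra\\
&=\ m-i+\theta\la\beta-i\alpha-\lambda,\delta\ra.
\end{align*}
Since $\theta^{-1}=1-\la\alpha,\delta\ra>0$, this says that $i\leq\la\beta-\lambda,\delta\ra$. By \eqref{eq:delta} and \eqref{eq:eta}, the right side is $\la\eta,\alpha^\vee\ra$.
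\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}
By \eqref{eq:mult}, it suffices to prove the following statement. Its proof uses the classical description of tensor product multiplicities by degree conditions along simple root subgroups \cite{PRV67}.

\begin{prop}\label{prop:lead}
If $\lambda\in C_S$, then $\cM_1(N\lambda,\eta')\neq0$ for some $N\geq1$ and some $\eta'\in X^+$.
\end{prop}

\begin{proof}
Choose $N$ so that $\eta'=N\eta$ is integral. It is dominant by Lemma \ref{lem:right}. On $U_L^+\times U^+$ define
$$\Phi(v,u)=\phi(v^{-1}u)^N.$$
Lemmas \ref{lem:left} and \ref{lem:right} give the hypotheses of Lemma \ref{lem:extend} for the group $L\times G$. So $\Phi$ extends to a nonzero element of $\opH^0_L(N\lambda)\otimes\opH^0(\eta')$. It is fixed by the diagonal action of $U_L^+$. For $t\in T$,
$$\Phi(tv,tu)=\big(N(\beta-\lambda-\eta)\big)(t)\,\Phi(v,u)=(\gamma^*\eta')(t)^{-1}\,\Phi(v,u),$$
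by \eqref{eq:eta}. Thus $\Phi$ has weight $\gamma^*\eta'$.
\end{proof}

\section{The rational case}\label{s:rational}

\subsection{Passage through the Lang map}
Suppose that $P$ is defined over $\Fq$. Then $M=L$, and $Q$ is opposite to $P$. The Lang map
$$\mathcal L:L\to L,\qquad\mathcal L(h)=h\varphi(h)^{-1},$$
is surjective and identifies $L/L(\Fq)$ with $L$. Taking norms over $L(\Fq)$, as we do below, is a device from \cite{Kos19}.

\begin{prop}\label{prop:lang}
Suppose that $\mu$ is minuscule and $P$ is defined over $\Fq$. If $\cR_1(\lambda)\neq0$, then $\cR_{U_P}(N\lambda)\neq0$ for $N=|L(\Fq)|$.
\end{prop}

\begin{proof}
Let $A\subseteq k[L]$ be the image of $k[G]^{U_P\times U_Q}$ under restriction. We first record two properties of $A$.

(i) \emph{If $\psi\in k[G]$ is right $U_Q$-invariant, then $\psi|_L\in A$.} Let $\psi_0$ be the component of $\psi$ fixed under conjugation by $\mu$. It is right $U_Q$-invariant and agrees with $\psi$ on $L$. Conjugation by $\mu$ contracts $U_P$ to the identity, so $\psi_0(ulu')=\psi_0(l)$ on the big cell $U_PLU_Q$. Hence $\psi_0$ is also left $U_P$-invariant.

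(ii) \emph{$A$ is integrally closed in $k[L]$.} Extend a function integral over $A$ to the big cell, invariantly under $U_P\times U_Q$. The extension is integral over $k[G]$, so it is regular on $G$.

Let $\mathfrak u$ be the Lie algebra of $U_P$. Let $\varrho(l)$ be the matrix of $\Ad(l)$ on $\mathfrak u$ in an $\Fq$-rational basis. As $\mu$ is minuscule, $U_Q$ acts trivially on $\operatorname{Lie}G/\operatorname{Lie}Q$. Apply (i) to the entries of the map
$$\Ad(g^{-1}):\mathfrak u\to\operatorname{Lie}G/\operatorname{Lie}Q\cong\mathfrak u.$$
It follows that the entries of $\varrho(l)^{-1}$ lie in $A$. Now
$$\varrho(h)^{(q)}=\varrho(\varphi(h))=\varrho(\mathcal L(h))^{-1}\varrho(h),$$
where $(q)$ raises each entry to the power $q$. So the $q$th powers of the entries of $\varrho$ are $\mathcal L^*A$-linear combinations of those entries. Hence the entries of $\varrho$ are integral over $\mathcal L^*A$.

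Let $0\neq f\in\cR_1(\lambda)$. By the surjectivity of $\mathcal L$ and the density of the big cell, $v=f(u_0)\neq0$ for some $u_0\in U_P$. For $h\in L$,
$$h\cdot v=f\big(hu_0h^{-1}\,\mathcal L(h)\big).$$
By (i), applied to the left translates of $f$, the coordinates of $(u,l)\mapsto f(ul)$ lie in $k[U_P]\otimes A$. Also $U_P\cong\mathfrak u$ as an $L$-variety, because $k[U_P]$ is generated by its part of degree one for $\mu$. So the coordinates of $h\mapsto h\cdot v$ are integral over $\mathcal L^*A$.

Put $w=\prod_{g\in L(\Fq)}g\cdot v$, the product being taken in the domain $k[L]$. This is a nonzero vector of $\opH^0_L(N\lambda)$ fixed by $L(\Fq)$. Hence $h\cdot w=f'(\mathcal L(h))$ for a morphism $f':L\to\opH^0_L(N\lambda)$, and $f'(ll'\varphi(l)^{-1})=l\cdot f'(l')$.

Right translation by $L(\Fq)$ fixes $\mathcal L^*A$, so the coordinates of $f'$ are integral over $A$. By (ii) they lie in $A$. Their $U_P\times U_Q$-invariant extensions to $G$ define a nonzero element of $\cR_{U_P}(N\lambda)$.
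\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Since $\zeta$ is smooth and surjective, $\Cz\subseteq C_S$. Conversely, let $\lambda\in C_S$. Propositions \ref{prop:lead} and \ref{prop:filt}(b) give $\cR_1(N\lambda)\neq0$ for some $N\geq1$. Proposition \ref{prop:lang} then gives $\lambda\in\la\Cz\ra$. \qed

\subsection{Shimura varieties}
\begin{proof}[Proof of Corollary \ref{cor:shimura}]
The map $\zeta$ extends to the toroidal compactification \cite{GK19}, and the extension is smooth \cite{And23}. It is surjective on each connected component; see \cite{GK22}. Since $S$ is proper, its components are zip schemes. The cocharacter $\mu$ is minuscule, and the condition on the place says that $P$ is defined over $\mathbb F_p$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:siegel}]
Here $G=GSp_{2n}$ and $\vartheta^2=1$. On each component of the Siegel modular variety, $\zeta$ is smooth and surjective \cite{Oor01,EG09}. Each $Y_\alpha$ is a curve lying over Ekedahl--Oort strata of dimension at most one. For $n\geq2$ these strata lie in the locus of $p$-rank zero, which is complete \cite{Oor01}. So each component is a zip scheme, and Theorems \ref{thm:main} and \ref{thm:zip} apply.

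The similitude character imposes no condition, and we ignore it. The classical weight $\kappa$ corresponds to the weight $\lambda=(-\kappa_n,\dots,-\kappa_1)$ of $GL_n$. Thus (a) holds if and only if
$$V(\nu)\subseteq V(N\lambda)\otimes V(p\nu)$$
for some $N\geq1$ and some integers $\nu_1\geq\dots\geq\nu_n\geq0$.

Up to multiples, tensor product decompositions are governed by the eigenvalues of sums of Hermitian matrices, and the resulting cone is rational polyhedral \cite{Ful00}. So the condition says that $\lambda$ is the spectrum of $A_1-pA_2$, where $A_1$ and $A_2$ are positive semidefinite with equal spectra. Such pairs are exactly the pairs $(ZZ^*,Z^*Z)$.
\end{proof}

\begin{example}
The matrix $Z=1$ gives the weight $(p-1,\dots,p-1)$ of the Hasse invariant. Let $Z$ be the weighted shift whose weights have squares $1+p+\dots+p^{n-2},\ \dots,\ 1+p,\ 1$. It gives the weight $(p+\dots+p^{n-1},-1,\dots,-1)$.

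For $n=2$, let $\nu_1\geq\nu_2$ be the eigenvalues of $Z^*Z$. Then $\kappa_1+\kappa_2=(p-1)(\nu_1+\nu_2)$ and $\kappa_2\geq p\nu_2-\nu_1$. Hence $\kappa_1+p\kappa_2\geq0$, which is the inequality found in \cite{GK18}.
\end{example}

\section{A counterexample}

Let $G$ and $\mu$ be as in Theorem \ref{thm:false}. Over $k$ we have $G=GL_3\times GL_3$ and $\varphi(g_1,g_2)=(g_2^{(q)},g_1^{(q)})$. The group $L$ consists of the pairs
$$l=(\operatorname{diag}(a,b),\operatorname{diag}(c,d)),\qquad a,d\in GL_1,\quad b,c\in GL_2.$$
The two factors of $Q$ are block upper triangular, of shapes $(2,1)$ and $(1,2)$.

\subsection{A zip scheme}
Let $E_1=E\cap(L\times G)$. We first show that every $E_1$-orbit over a suitable valued field has an integral point. Let $K$ be the field of Hahn series over $k$ with real exponents, and let $R$ be its valuation ring. The field $K$ is algebraically closed and spherically complete, with value group $\mathbb R$. So every ultrametric norm on $K^r$ has an orthonormal basis adapted to any given subspace; see \cite[\S1]{BE21}.

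\begin{lemma}\label{lem:fixed}
For every $g\in G(K)$ there is $e\in(E_1\cap E')(K)$ with $e\cdot g\in G(R)$.
\end{lemma}

\begin{proof}
Consider the pairs $(n_1,n_2)$ of ultrametric norms on $K^3$ for which the blocks of the corresponding factor of $L$ are orthogonal. They form a complete metric space under the supremum of $|\log(n_i/n_i')|$. The group $L(K)$ acts transitively on it.

Given such a pair, pull $n_1$ back by $g_1$. Pass to the induced norms on the subspace stabilized by the first factor of $Q$ and on its quotient. Let $n$ be their orthogonal sum, and put $n_2'(v)=n(v^{(q)})^{1/q}$. Define $n_1'$ from $n_2$ and $g_2$ in the same way. The map $(n_1,n_2)\mapsto(n_1',n_2')$ multiplies distances by at most $1/q$, so it has a fixed point.

After replacing $g$ by $\hat l\cdot g$ for a suitable $l\in L(K)$, the fixed point is the standard pair of norms. Choosing adapted orthonormal bases then gives $gu'\in G(R)$ for some $u'\in U_Q(K)$. This produces an element of $E_1(K)$ with the required property. Since $L(K)=L(R)B_L(K)$, it can be modified by an element of $E_1(R)$ so as to lie in $E'(K)$.
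\end{proof}

Embed $L$ in $PGL_7$ through $GL_6\times1$. Let $\Sigma$ be the open set of matrices of rank $7$ in the projective space of $7\times8$ matrices. Its complement has codimension two, so $\cO(\Sigma)=k$. It is a Zariski locally trivial $PGL_7$-torsor over a Grassmannian, so $\Sigma\to L\backslash\Sigma$ is an $L$-torsor over a variety. Put
$$S=E_1\backslash(G\times\Sigma)=L\backslash(G/U_Q\times\Sigma).$$
This is a connected scheme of finite type, by descent, since $G/U_Q$ is quasi-affine. The composite $S\to[E_1\backslash G]\to\Zip$ is smooth and surjective. Moreover
$$\opH^0(S,\cV(\lambda))=\cR_1(\lambda).$$

We have $E=E'E_1$ and $\cO(\Sigma)=k$. So a regular function on $Y_\alpha$ is the same as an $(E_1\cap E')$-invariant regular function on the closed subvariety $P_\alpha\dot z^{-1}$ of $G$. By Lemma \ref{lem:fixed}, all values of such a function on $K$-points lie in $R$. A nonconstant function takes all but finitely many values in $K$, so the function is constant. Thus $S$ is a zip scheme.

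\subsection{Proof of Theorem \ref{thm:false}}
Define three matrices of functions on $G$:
\begin{itemize}
\item $\mathbf x$, the block of $g_1$ in rows $2,3$ and columns $1,2$;
\item $\mathbf y$, the block of $g_2$ in rows $1,2$ and column $1$;
\item $\mathbf w$, the block of $g_2^{-1}$ in rows $2,3$ and column $3$.
\end{itemize}
They are right $U_Q$-invariant. Under $\hat l$ they become
$$b\,\mathbf x\,(c^{(q)})^{-1},\qquad c\,\mathbf y\,a^{-q},\qquad b^{(q)}\,\mathbf w\,d^{-1}.$$
Hence the function
$$f=\det\big((\mathbf x\,\mathbf y^{(q)})^{(q)},\ \mathbf w\big)$$
transforms by the character $a^{-q^3}(\det b)^qd^{-1}$ of $L$. When $g_2=1$, it is the $q$th power of the $(2,1)$ entry of $g_1$, so it is nonzero. Therefore $C_S$ contains
$$\lambda=(\lambda^1,\lambda^2)=\big((-q^3,q,q),\ (0,0,-1)\big).$$

Suppose that $\lambda\in\la\Cz\ra$. Since $\lambda$ is a character of $L$, Theorem \ref{thm:zip} gives $N\geq1$ and a dominant weight $\nu=(\nu^1,\nu^2)$ with
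$$\nu^1=N\lambda^1+q\nu^2,\qquad\nu^2=N\lambda^2+q\nu^1.$$
Solving these equations gives $(q^2-1)\nu^1=N(q^3,-q,0)$. This weight is not dominant, a contradiction. \qed

\end{document}
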